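\documentclass{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathcal P}

\title{Thin position and the stabilization problem for bridge spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin position, bridge spheres, perturbation, width, total curvature}
\subjclass[2020]{Primary 57K10}

\begin{document}

\begin{abstract}
Birman proved that any two bridge spheres of a knot become isotopic after enough perturbations. The stabilization problem asks how many are needed. We show that bridge spheres with $p$ and $q$ bridges always have a common perturbation with at most $C(p+q)^7$ bridges, where $C$ does not depend on the knot. As a consequence, any two positions of a knot of width at most $w$ are joined by an isotopy whose width is bounded by a polynomial in $w$. The same holds with total curvature in place of width.
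\end{abstract}

\maketitle

Gabai's thin position [G] simplifies a knot by minimizing a complexity of its height function. Building on work of Thompson [T], Wu [W] showed that a minimizer either is a bridge position or has an essential level sphere. Much less is known about how different positions of one knot are related. Both width and bridge number have local minima which are not global [Z1, OT], so a knot may have to be made more complicated on the way from one position to another. Birman [B] proved that any two bridge spheres of a knot have a common perturbation (see also [H]), and the stabilization problem asks how large this must be.

For Heegaard splittings, Rubinstein and Scharlemann [RS] gave a linear bound in non-Haken manifolds, and Johnson [J] gave one in all closed manifolds. Their arguments add handles to the surface, so they do not apply when the surface has to remain a sphere. For bridge spheres, Johnson and Tomova [JT] showed that $n$ perturbations may be needed to exchange the two sides of an $n$-bridge sphere. As far as we know, there has been no upper bound independent of the knot. We prove such a bound here.

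\begin{theorem}
There is a constant $C$ with the following property. If $P$ and $Q$ are bridge spheres of a knot $K$ in $S^3$, with $p$ and $q$ bridges, then they have a common perturbation with at most $C(p+q)^7$ bridges.
\end{theorem}

We do not expect the exponent to be sharp, and we do not know whether a linear bound holds.

We begin by fixing terminology. Constants implied by $O(\cdot)$ are absolute. Isotopies of surfaces are isotopies of the pair $(S^3,K)$. The points where a sphere meets $K$ are its \emph{punctures}. A circle in the sphere is \emph{trivial} if it bounds a disk there with no punctures, and \emph{essential} otherwise. A \emph{compressing disk} misses $K$ and meets the sphere only in its boundary, which is essential.

A \emph{$b$-bridge sphere} cuts $(S^3,K)$ into two trivial $b$-string tangles, labeled lower and upper. Isotopies must respect the labels. A \emph{perturbation} adds a small maximum and minimum next to a puncture. The result does not depend on the puncture, since the new pair can be slid over a bridge. We write $P\sim_N Q$ if $P$ and $Q$ become isotopic when both are perturbed until they have $N$ bridges. This is an equivalence relation on bridge spheres with at most $N$ bridges. It is preserved by diffeomorphisms of the pair and by increasing $N$.

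A \emph{body} is built from disjoint pieces, each of which is a ball containing one trivial arc or a product $S^2\times I$ containing at least two vertical arcs. The pieces are joined in the pattern of a tree by $1$-handles missing the arcs, attached to the balls and to the spheres $S^2\times 1$. The spheres $S^2\times 0$ form the negative boundary, which has no compressing disk in the body. The remaining boundary sphere is the positive boundary.

A \emph{sweep} is a Morse function $g$ on $S^3$, with no critical points on $K$, such that $g|K$ is Morse and every component of every regular level is a sphere. The last condition is equivalent to $g$ having one fewer critical point of index $1$ than of index $0$. Let $b(g)$ be the number of maxima of $g|K$. The \emph{length} of an arc or a finite graph is the least number of arcs, each monotone for $g$, into which its edges can be divided.

A sweep determines a $b(g)$-bridge sphere $[g]$ as follows. At each minimum of $g|K$ create a small cancelling pair of critical points of indices $0$ and $1$, with the point of index $0$ on $K$. Do the same with indices $3$ and $2$ at each maximum. Choose a generic gradient-like vector field tangent to $K$. The descending manifolds of the points of index $0$ and $1$ form a tree, and a regular neighborhood of this tree is the lower ball of $[g]$. Every bridge sphere arises in this way from an ordinary height function.

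In a generic path of such vector fields no trajectory descends from a point of index $1$ to a point of index $2$. Hence, as for Heegaard splittings, $[g]$ is well defined up to isotopy and has the following properties.

\begin{itemize}
\item[(A)] $[g]$ is unchanged if, away from $K$, we raise or lower a critical point keeping the same vector field, or create or cancel a pair of indices $0,1$ or $2,3$.
\item[(B)] If $K$ is moved by a generic isotopy, then $[g]$ changes only at births and deaths of critical points of $g|K$, where it changes by a perturbation or its inverse. So if $K$ never has more than $N$ maxima, the initial and final bridge spheres are related by $\sim_N$.
\end{itemize}

We will apply (B) to finger moves. If $K$ is pushed along an arc of length $\ell$, the two sides of the finger run parallel to the arc, so at each moment only $O(\ell)$ maxima have been added.

We also use three known results. The first is the genus zero case of the theorem of Hayashi and Shimokawa that bridge surfaces of trivial tangles are standard [HS1]; see also [Z2].

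\begin{itemize}
\item[(C)] Let $R$ and $S$ be disjoint bridge spheres, with the lower ball of $R$ inside that of $S$. If the region between them is a body with negative boundary $R$, then $S$ is obtained from $R$ by perturbations.
\end{itemize}

The second is due to Matou\v sek, Sedgwick, Tancer and Wagner [MSTW].

\begin{itemize}
\item[(D)] Let $\alpha$ and $\beta$ be systems of $k$ and $l$ disjoint proper arcs in a compact planar surface $\Sigma$. There is a homeomorphism $\varphi$ of $\Sigma$, fixing $\partial\Sigma$ pointwise, such that $\varphi(\beta)$ crosses $\alpha$ in $O(kl)$ points. The bound is independent of the number of components of $\partial \Sigma$.
\end{itemize}

Suppose that an annulus or torus is foliated by level circles. A \emph{fold} is one of these circles along which the height has a local maximum or minimum. The third result is the fact that an incompressible annulus in a product is vertical or boundary parallel [Wa].

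\begin{itemize}
\item[(E)] Suppose $K$ is vertical in $S^2\times I$. Any system of disjoint proper annuli which miss $K$ and have essential boundary circles can be isotoped, relative to the boundary, so that each annulus is foliated by level circles and has at most one fold.
\end{itemize}

\medskip
\noindent\emph{Proof of Theorem 1.}
Perturbing once if necessary, assume $p,q\ge2$, and put $n=p+q$. We will thin $P$ to a system of spheres and make this system simple with respect to a sweep for $Q$, at the cost of some twisting along tori. We will then drag $K$ along the spheres until $P$ has a short spine. Here a \emph{spine} of an $r$-bridge sphere is a tree meeting $K$ in $r$ points or arcs, whose regular neighborhood in the pair is the lower ball. The first lemma shows why a short spine is enough.

\begin{lemma}
Let $g$ be a sweep, and let $R$ be an $r$-bridge sphere with a spine $\Gamma$ of length $\ell\ge 1$. Then $R\sim_N[g]$ for some $N=b(g)+O(r\ell)$.
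\end{lemma}

\begin{proof}
We may assume that $\Gamma\cap K$ consists of $r$ arcs. Thicken $\Gamma$ to a thin disk $\Delta$ in which these arcs are properly embedded, and write the lower ball as $\Delta\times[-1,1]$. From a point $o\in\Delta\times\frac12$ draw $r$ paths, disjoint except at $o$. The $i$-th path runs in $\Delta\times\frac12$ parallel to an embedded path of $\Gamma$, and then drops to the $i$-th arc. These paths form a spine of $R$, and each has length $O(\ell)$.

Create a pair of critical points of indices $0$ and $1$, the former at $o$, and let $B$ be a small ball around $o$ bounded by a level sphere. Push $K$ along the $r$ paths until each finger ends in $B$, with a single minimum there. This adds $O(r\ell)$ maxima and carries $R$ to $\partial B$.

Let $S$ be the bridge sphere of the resulting sweep. Its lower ball is obtained from $B$ by adding $0$-handles and $1$-handles in the pattern of a tree. By (C), $S$ is a perturbation of $R$. By (A) and (B), $S\sim_N[g]$.
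\end{proof}

Next we thin $P$, following Scharlemann and Thompson [ST] and Hayashi and Shimokawa [HS2]. A \emph{decomposition} is a system of disjoint spheres, called thick and thin, which cuts $(S^3,K)$ into bodies, called lower and upper. Each thick sphere is the positive boundary of a lower body and of an upper body. Each thin sphere lies in the negative boundary of a lower body and of an upper body.

We regard the balls and handles of the lower bodies as $0$- and $1$-handles, and those of the upper bodies as $3$- and $2$-handles. Then $K$ is a union of flow lines, and the decomposition determines a bridge sphere as before.

\begin{lemma}
There is a decomposition $\PP$ with the following properties.
\begin{enumerate}
\item It has at most $2p$ spheres, each with at most $2p$ punctures.
\item Every body contains a $1$-handle or a $2$-handle.
\item No thick sphere has disjoint compressing disks in its lower and upper bodies.
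\item Up to isotopy, $P$ has a spine consisting of $p$ arcs of $K$ and $p-1$ arcs which lie in thick spheres and join punctures.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $P$ as the only thick sphere. Suppose a thick sphere $H$ has disjoint compressing disks $D_-$ and $D_+$ in its lower and upper bodies. After handle slides these are the cocore of a $1$-handle and the core of a $2$-handle. Attach the two handles in the opposite order. This replaces $H$ by four thick spheres, obtained by compressing along $D_-$ or along $D_+$, and three thin spheres, obtained by compressing along both.

All of these spheres have punctures. This is clear except for the sphere containing copies of both disks, and if that sphere missed $K$ it would separate $K$. In particular each new thick sphere has fewer punctures than $H$.

If some body is a single product, delete its two boundary spheres. Each of these two operations lexicographically lowers the nonincreasing list of puncture numbers of the thick spheres. So the process stops, at a decomposition satisfying (3). The operations only slide and reorder handles, so the associated bridge sphere is still $P$, and there are still $p-1$ handles of index $1$.

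A remaining body with no $1$- or $2$-handle would be a ball with one arc. The body across its thick sphere would be another such ball, giving $p=1$. This proves (2). There are therefore at most $p-1$ thick spheres, and fewer thin ones because the dual graph is a tree. This proves (1).

For (4), work upward through the lower bodies, sliding each foot of each $1$-handle very close to a strand of $K$. The trajectories descending from the feet then run parallel to $K$ down to its minima. Add to the resulting spine the $p$ arcs of $K$ outside the $3$-handles, and slide the ends of the trajectories up along these arcs. The $p-1$ edges now run from strand to strand over single $1$-handles, and they can be pushed simultaneously into the thick spheres.
\end{proof}

Let $g$ be a height function with $[g]=Q$. A \emph{level curve} of a surface $F$ is a component of a level set of $g|F$ containing no critical point. A long tube of $\PP$ with nothing inside it could be knotted in an uncontrolled way. The next lemma rules this out by a sweepout argument of the kind used in [RS].

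\begin{lemma}
After an isotopy of $\PP$, the following hold.
\begin{enumerate}
\item $g|\PP$ is Morse, and every puncture is a local extremum of it.
\item Each component of a level set of $g|\PP$ contains at most one critical point, or else contains two saddles and has a neighborhood bounded by four essential curves.
\item No level curve of $\PP$ bounds a compressing disk in a body.
\end{enumerate}
\end{lemma}

\begin{proof}
The two bodies adjacent to a thick sphere $H$ are swept out by parallel copies $H_s$, $0\le s\le1$, to which $K$ is transverse. Take $H_0$ very close to the union of the negative boundary and the core graph of the lower body. By Lemma 3(2) this graph has an edge. A level sphere crossing the edge transversally meets $H_0$ in a curve which bounds a compressing disk in the lower body. Choose $H_1$ similarly in the upper body.

By an isotopy supported near $K$, arrange that all critical points of $g|K$ lie in a short arc of $K$ missing all the $H_s$ and all the thin spheres. By another isotopy near $K$, make each puncture of each of these spheres a nondegenerate extremum of $g$ on that sphere. Make $g$ generic on the thin spheres, and make each family $g|H_s$ generic. Thus, except for finitely many $s$, the function $g|H_s$ is Morse with distinct critical values. At an exceptional $s$ there is one birth or death, or one pair of equal critical values.

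Let $U_-$ be the set of $s$ for which some level curve of $H_s$ bounds a compressing disk in the lower body. Define $U_+$ in the same way using the upper body. These sets are open and nonempty. They are disjoint by Lemma 3(3), since two level curves are equal or disjoint. Hence some $s$ lies in neither.

If this $s$ is exceptional, consider changing it slightly. A new isotopy class of essential level curves can appear only if two saddles lie in one level component. A neighborhood of that component is a four-holed sphere. If one of its boundary curves is trivial, then the new level curve is trivial or parallel to an old one. So either $H_s$ already satisfies (1) and (2), or we can replace $s$ by a nearby nonexceptional value outside $U_-\cup U_+$.

Replace each $H$ by its $H_s$. Condition (3) holds automatically for thin spheres.
\end{proof}

We say that $\PP$ is \emph{tubular} if it is a disjoint union of nodes and tubes, in the following sense. A \emph{node} is either a puncture which is a local extremum of $g|\PP$, or a level component containing one or two saddles. A \emph{tube} is an open annulus foliated by level circles, transverse to the levels except at finitely many folds.

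The move in the next proof is a variant of Schultens' removal of inessential saddles [S1]. As in [W], a disk is used to let the parts of $K$ on its two sides be swept independently. This is why we allow sweeps with disconnected levels.

\begin{lemma}
There is a sweep $g$ with $[g]=Q$ and at most $4q$ critical points such that, after an isotopy, $\PP$ is tubular with $O(n^2)$ nodes and tubes. At all but finitely many heights, every circle in which $\PP$ meets a level sphere is essential in that level sphere.
\end{lemma}

\begin{proof}
Start with the position in Lemma 4. By small adjustments, here and below, we keep distinct singular components of $g|\PP$ and the critical points of $g$ and $g|K$ all at different heights.

For each sphere of $\PP$, collapse the components of the level sets to points to obtain a tree. The punctures are among its leaves. Call the subtree which they span the \emph{core}. Its edges correspond to the essential level curves. The nodes will be the punctures and the vertices where at least three core edges meet. By Lemma 3(1) there are $O(n^2)$ of them. We must remove the edges outside the cores.

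Consider a leaf edge outside a core. It corresponds to an unpunctured open disk $D\subset\PP$ with one critical point, say a maximum, whose frontier is a figure eight $\sigma$. In its level sphere, $\sigma$ bounds two monogons and a bigon. The level curves of $D$ near $\sigma$ run along the boundary of one of these faces, say $E$.

Take a circle in $E$ close to $\partial E$ and push it slightly below the level of $\sigma$. It bounds a disk $D'$ which runs parallel to $D$, misses $\PP\cup K$, and has a maximum as its only critical point. Near that maximum create a pair of critical points of $g$ of indices $2$ and $3$, so that $D'$ is the descending disk of the point of index $2$. (In local coordinates, $g=u-x^2-y^2$ and $D'=\{u=0\}$, and the pair is created in the $u$-direction.) Now lower the point of index $2$ below the level of $\sigma$, changing $g$ only near $D'$, as in [M2].

By (A) the class $[g]$ is unchanged, and so is $g$ near $\PP\cup K$. The level sphere containing $\sigma$ has been surgered along $D'$. Hence the interior of the new face $E$ misses $\PP\cup K$, as does the thin region between $D$ and $E$. There are two cases.

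\begin{itemize}
\item If $E$ is a monogon, push $D$ across this region and cancel its maximum with the saddle.
\item If $E$ is the bigon, then $D$ together with a neighborhood of $\sigma$ is an annulus, parallel across this region to a level annulus just below $\sigma$. Isotope it to an annulus with a single fold.
\end{itemize}

If some saddle lies outside a core, choose one farthest from the core. It has two leaf edges, at least one of which gives a monogon, and we cancel that one. Eventually every edge outside the cores is a leaf edge attached to a core, and we remove it by whichever case applies. Now $\PP$ is tubular.

Every level curve is now essential in $\PP$ and isotopic to one of the original level curves, so Lemma 4(3) still holds. Suppose that, at a generic height, one of these curves bounds an unpunctured disk in its level sphere. An innermost curve in that disk then bounds a compressing disk in a body, which is impossible. This proves the last assertion. In particular $\PP$ misses the unpunctured level spheres.

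It remains to reduce the number of critical points. Collapse the level components of $g$ in $S^3$ to points. The result is a tree $X$, and the image of $K$ is a subtree $X_K$. At each trivalent vertex there is one level sphere on one side and there are two on the other.

If some trivalent vertex lies outside $X_K$, one farthest from $X_K$ has an unpunctured leaf edge on the side with two spheres. If all trivalent vertices lie in $X_K$, then any unpunctured leaf edge is on the side with two spheres, because the single sphere on the other side has punctures. In either case the two ends of the edge are a cancelling pair of indices $0,1$ or $2,3$. The cancellation is supported near the ball swept out by the edge, which misses $\PP\cup K$.

When no such cancellation is possible, every leaf edge has punctured spheres and so contains a critical point of $g|K$. Then $X$ has at most $2q$ leaves and at most $4q$ vertices. The innermost curve argument above applies to the new sweep as well.
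\end{proof}

The tubes may still have arbitrarily many folds, for instance by spiraling around a torus. We now remove most of them by twisting, and show that the twisting can be undone with a bounded number of perturbations.

\begin{lemma}
There is a diffeomorphism $\Phi$ of $(S^3,K)$ such that
\begin{enumerate}
\item after an isotopy, $\Phi(\PP)$ is tubular with $O(n^2)$ nodes and tubes and $O(n^5)$ folds;
\item $\Phi(Q)\sim_N Q$ for some $N=O(n^6)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a level \emph{critical} if it contains a critical point of $g$ or $g|K$, and \emph{special} if it is critical or contains a node. There are $O(n)$ critical levels and $O(n^2)$ special levels. Remove small neighborhoods of the nodes from the tubes, so that the tubes become compact annuli. They cross the special levels transversally.

Call two circles of tubes in a special level \emph{parallel} if they cobound an annulus in that level which misses $K$, the nodes and the critical points. In a nearby level these circles are disjoint essential curves on spheres with at most $2q$ punctures in all, so they fall into $O(n)$ isotopy classes. The one node or critical point in the special level divides at most one class in two. So each special level has $O(n)$ parallel classes.

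Enclose each class in a level annulus, called a \emph{cross annulus}. Choose these to be disjoint, to miss $K$ and the critical points, and to meet $\PP$ only in the given circles. There are $O(n^3)$ cross annuli, of which $O(n^2)$ lie in critical levels.

Thicken the union of the tubes and the cross annuli to a $3$-manifold $Z$ in which they are properly embedded. We may assume that $Z$ misses $K$, meets $\PP$ only in the tubes, and meets the special levels only in the cross annuli. It is a circle bundle over a compact surface $\Sigma$, possibly disconnected. Since $S^3$ contains no Klein bottle and no nonseparating torus, every component of $\Sigma$ is planar, and $Z=\Sigma\times S^1$. The cross annuli are $\alpha\times S^1$ and the tubes are $\beta\times S^1$, for systems of disjoint proper arcs $\alpha$ and $\beta$.

Apply (D) to each component of $\Sigma$. We obtain $\varphi$, which we may take to be smooth, such that $\varphi(\beta)$ crosses $\alpha$ transversally in $O(n^5)$ points. Let $\Phi$ be $\varphi\times\mathrm{id}$ on $Z$ and the identity elsewhere.

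The system $\Phi(\PP)$ has the same nodes as $\PP$, and its tubes meet the special levels in $O(n^5)$ circles. Remove thin neighborhoods of the special levels from $S^3$. What remains is a union of products in which $K$ is vertical. By Lemma 5, $\Phi(\PP)$ meets these products in $O(n^5)$ annuli with essential boundary circles. Now (E) gives (1).

For (2), note that the diffeomorphisms $\Psi$ with $\Psi(Q)\sim_NQ$ form a group. It therefore suffices to treat generators of the mapping class group of each component of $\Sigma$, relative to its boundary.

Let $\alpha'\subset\alpha$ consist of the $O(n^2)$ arcs coming from critical levels. Using a spanning tree of the graph dual to $\alpha'$, join a base point to each boundary circle by a ray which crosses each arc of $\alpha'$ at most once. Take the rays to be disjoint away from the base point. The mapping class group is generated by Dehn twists about the boundary circles and about the curves which enclose two boundary circles together with their two rays. These are the standard generators of the framed pure braid group. Each of these curves $c$ meets each arc of $\alpha'$ at most six times.

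The twist about $c$ lifts to a twist $\tau$ along the torus $T=c\times S^1$. This torus meets the critical levels in $O(n^2)$ circles. If there are none, then $T$ lies in a product region, so it lies in a ball missing $K$ or bounds a solid torus missing $K$. In that case $\tau$ is isotopic to the identity.

Otherwise, apply (E) between the critical levels, so that $T$ is foliated by level circles with $O(n^2)$ folds. The direction of the twist crosses each level circle once. It can therefore be represented by a family of parallel curves on $T$, each of length $O(n^2)$.

In the definition of $[g]$, choose the vector field to be tangent to $T$ away from the folds, and to cross $T$ in one direction only near each fold. A generic trajectory then meets $T$ at most once for each fold. The resulting spine $\Gamma$ of $Q$ is a union of $O(n)$ trajectories, so it meets $T$ in $O(n^3)$ points. Its length is $O(n^2)$, allowing for the local changes of $g$ at the extrema of $K$.

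If $\tau$ is supported in a thin collar of $T$, it inserts a curve of length $O(n^2)$ into $\Gamma$ at each point of $\Gamma\cap T$. Thus $\tau(\Gamma)$ is a spine of $\tau(Q)$ of length $O(n^5)$. Lemma 2 gives $\tau(Q)\sim_NQ$ with $N=O(n^6)$.
\end{proof}

We can now finish the proof of Theorem 1. Put $\Phi(\PP)$ in the position given by Lemma 6(1). In each of its thick spheres $H$, choose a tree whose leaves are the punctures. The tree consists of a piece of bounded length near each node and a spanning arc of each tube, monotone between the folds. These trees have total length $O(n^5)$.

After a small isotopy, each $H$ contains a small level disk $\delta_H$ near a point of its tree. Join the punctures of $H$ to $\delta_H$ by disjoint arcs in $H$, parallel to embedded paths in the tree. Push $K$ along these arcs, by an ambient isotopy which preserves each sphere, until all punctures of $H$ lie in $\delta_H$. Each sphere has at most $2p$ punctures, so this adds $O(n^6)$ maxima. Let $g'$ be the resulting sweep. By (B), $[g']\sim_NQ$ with $N=O(n^6)$.

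By Lemma 3(4), $\Phi(P)$ has a spine consisting of arcs of $K$ and $p-1$ arcs in the thick spheres. Since $H-\delta_H$ is now an unpunctured disk, the arcs in $H$ can be isotoped into $\delta_H$. They are then level, and after a small tilt each has length at most two. So this spine has length $O(n^6)$ with respect to $g'$.

By Lemma 2 and Lemma 6(2), there is $N=O(n^7)$ such that
$$\Phi(P)\sim_N[g']\sim_NQ\sim_N\Phi(Q).$$
Applying $\Phi^{-1}$ gives $P\sim_NQ$. \qed

\medskip

A \emph{position} of a knot is a representative in $\mathbb R^3$ on which the height $z$ is Morse with distinct critical values. Its \emph{width} is the total number of its intersections with a set of level planes, one between each pair of consecutive critical values. Schultens [S2] organized the positions of a knot into a width complex, and Zupan [Z1] showed that even for the unknot one cannot always reach a thin position without first increasing the width. Theorem 1 bounds the increase, uniformly over all knots. In particular it applies to any two thin positions.

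\begin{corollary}
Two positions of the same knot with at most $b$ maxima are joined by a generic isotopy with $O(b^7)$ maxima at all times. Two positions of the same knot with width at most $w$ are joined by a generic isotopy with width $O(w^{14})$ at all times.
\end{corollary}

\begin{proof}
Raise the maxima above the minima to obtain two bridge positions. By Theorem 1, after both are perturbed to have $N=O(b^7)$ bridges, an orientation preserving diffeomorphism carries one to the other and preserves the level bridge sphere and its sides. The two positions are then plats in the same double coset of the Hilden group. The generators of this group are realized by isotopies through $N$-bridge positions [B, Hi]. This proves the first statement. The second follows, since a position of width $w$ has at most $w$ maxima, and a position with $N$ maxima has width at most $4N^2$.
\end{proof}

Milnor's formula for total curvature turns this into a statement which does not mention a height function.

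\begin{corollary}
Two isotopic smooth knots in $\mathbb R^3$ with total curvature at most $\kappa$ are isotopic through smooth knots with total curvature $O(\kappa^7)$.
\end{corollary}

\begin{proof}
For a smooth knot $k$ and a unit vector $v$, let $\mu(v)$ be the number of maxima of $k$ in the direction $v$. The total curvature of $k$ is $2\pi$ times the average of $\mu$ over the unit sphere [M1]. By the Hardy--Littlewood maximal inequality, each of the given knots has a generic direction $v$ such that the average of $\mu$ over every cap centered at $v$ is $O(\kappa)$. Rotate the knot so that $v$ is vertical. It is then a position with $O(\kappa)$ maxima.

Stretch the vertical coordinate by a factor $\lambda\ge1$. The total curvature becomes $2\pi$ times the average of the original function $\mu$ against the probability density
$$\lambda^{-1}(\sin^2\theta+\lambda^{-2}\cos^2\theta)^{-3/2},$$
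where $\theta$ is the angle from the vertical. This density decreases from the poles to the equator, and $\mu(-v)=\mu(v)$. So the weighted average is a convex combination of averages over caps, and the total curvature is $O(\kappa)$ for every $\lambda$.

Join the two positions by an isotopy $k_t$ as in Corollary 7, with at most $N=O(\kappa^7)$ maxima. The only degenerate critical points that occur are births and deaths. By compactness, there is a neighborhood of the poles in whose directions every $k_t$ has at most $N+1$ maxima. Outside this neighborhood the density tends uniformly to zero as $\lambda\to\infty$, and the total curvatures of the $k_t$ are bounded. Hence, for large $\lambda$, every stretched $k_t$ has total curvature at most $2\pi(N+2)$. The required isotopy stretches the first knot, follows the stretched family, and then undoes the stretching of the second.
\end{proof}

\end{document}
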